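# The arithmetic of integral tropical homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the integral tropical homology of a smooth tropical limit computes the homology of a nearby complex fiber. Fix a subfield $k\subset\mathbb C$ and a prime $\ell$. We prove that the two agree at $\ell$ for all $n$-dimensional projective families with coefficients in $k$ if and only if $n\le [k(\mu_\ell):k]$. For rational coefficients this means $\ell>n$.

We also construct arbitrarily many projective families with the same smooth tropicalization and pairwise non-isomorphic first homology groups. Thus a smooth projective tropical variety determines neither the fundamental group nor the integral homology of its realizations.

The comparison theorem follows from Galois weights. The counterexamples come from two operations that preserve tropical smoothness, which we call *folding* and *descent*.

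## 1. Introduction

Tropicalization records the absolute values of the coordinates along a degenerating family and forgets their arguments. When the tropical limit $\Sigma$ is smooth, rational homology does not notice the loss: Itenberg, Katzarkov, Mikhalkin and Zharkov [IKMZ] showed that the groups $H_q(\Sigma,\mathcal F_p)\otimes\mathbb Q$ give the Hodge numbers of a nearby fiber $X_t$. Elmaazouz and Helminck [EH] recover the full homotopy type of $X_t$ by attaching angular data to $\Sigma$.

This leaves a basic question for tropical homotopy theory: how much of the integral topology is already contained in $\Sigma$? The first test is the formula

$$H_m(X_t,\mathbb Z)\;\overset{?}{\cong}\;\bigoplus_{p+q=m}H_q(\Sigma,\mathcal F_p).\tag{1.1}$$

In this paper we determine its exact range of validity. The answer depends on the field in which the coefficients of the family lie.

**Example 1.1.** Localized at a prime $\ell$, formula (1.1) holds for all $n$-dimensional families in precisely the following cases.

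| Coefficients | Condition |
|---|---|
| $\mathbb Q$ | $n<\ell$ |
| $\mathbb R$ | $n=1$, or $n=2$ and $\ell$ is odd |
| $\mathbb C$ | $n=1$ |

### 1.1. Summary of the main results

A *family over $k$* is a projective scheme $X\subset\mathbb P^N$ defined by convergent Puiseux series with coefficients in $k$. We call it *tropically smooth* if its initial degenerations are very affine linear spaces and it is a product near the coordinate hyperplanes, see Definition 2.1. Its tropicalization $\Sigma_X$ is then a smooth projective tropical variety in the sense of [IKMZ].

**Theorem A.** *Let $k\subset\mathbb C$ be a subfield, let $\ell$ be a prime, and put $d=[k(\mu_\ell):k]$.*

1. *If $n\le d$, then every tropically smooth family $X$ of dimension $n$ over $k$ satisfies*
$$H_m(X_t,\mathbb Z)\otimes\mathbb Z_{(\ell)}\cong\bigoplus_{p+q=m}H_q(\Sigma_X,\mathcal F_p)\otimes\mathbb Z_{(\ell)}\quad\text{for all }m.$$
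2. *For every $n>d$ there is a tropically smooth family $X$ of dimension $n$ over $k$ with*
$$\sum_m\dim H^m(X_t,\mathbb F_\ell)<\sum_{p,q}\dim H^q(\Sigma_X,\mathcal F^p\otimes\mathbb F_\ell).$$
*In particular, the formula in (1) fails for $X$.*

One might hope to repair (1.1) with a finer invariant of $\Sigma$. Our second theorem rules this out.

**Theorem B.** *Let $\ell$ be a prime, $\nu\ge1$ and $n\ge2$. There are tropically smooth families $X_0,\dots,X_\nu\subset\mathbb P^M$ of connected $n$-folds over $\mathbb Q(\mu_{\ell^\nu})$ that have the same tropicalization and satisfy*
$$H_1(X_{j,t},\mathbb Z)\cong\mathbb Z^b\oplus\mathbb Z/\ell^{\nu+j}\oplus\mathbb Z/\ell^{\nu-j}$$
*for some $b$ independent of $j$.*

The angular data of [EH] is therefore indispensable, already for the first homology of a projective surface.

### 1.2. Constructing tropically smooth varieties

Theorem A(1) is a short weight argument. The main difficulty lies in producing embedded tropically smooth varieties with prescribed torsion phenomena. We use two constructions.

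* *Folding* (Proposition 4.1) replaces $X$ by a finite cover on which $\mathcal O(1)$ acquires a root. It kills no cohomology of $\Sigma_X$.
* *Descent* (Proposition 5.1) gives a tropically smooth embedding of a free quotient $(Y\times W)/\Gamma$. Here $Y$ is any tropically smooth variety on which a finite group $\Gamma$ acts by permuting coordinates.

For Theorem A(2), we use descent to find a nonzero class in $H^{d+1}(\Sigma_X,\mathbb F_\ell)$ whose image in $H^{d+1}(X_t,\mathbb F_\ell)$ is a multiple of the hyperplane class. After folding, this class vanishes on the complex fiber and survives on the tropicalization.

### 1.3. Context and related work

Formula (1.1) holds for hyperplane complements by Zharkov [Zh]. Arnal, Renaudineau and Shaw [ARS] proved torsion-freeness for a large class of tropical hypersurfaces, and Pasquereau [Pa] recently exhibited torsion in the homology of other smooth tropical surfaces. For further comparison results with rational coefficients, see [AAPS, Mi]. Mod 2 tropical homology bounds the Betti numbers of real patchworks [RRS]. Theorem A(2) shows that its total dimension can exceed that of the complexification.

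Rybnikov [Ry] showed that a matroid does not determine the fundamental group of a hyperplane complement. His examples are affine and have isomorphic homology. Binder and Katz [BK] proved that the unipotent fundamental group is a tropical invariant. Theorem B shows that the abelianized fundamental group is not.

The use of cyclotomic weights with torsion coefficients is not new. It appears in Bloch and Kato's work on ordinary varieties [BlK], and in partial formality theorems for hyperplane complements [CH, DH]. Folding is a tropical form of the Bloch–Gieseker covering trick [BG], built on the alcove triangulation of [KKMS]. Descent combines the Godeaux–Serre construction [Se] with degenerate theta functions as in [Mu]. For curves, smooth tropicalizations were constructed by Jell [Je].

### 1.4. Outline

Section 2 collects preliminaries, and Section 3 proves Theorem A(1). Sections 4 and 5 treat folding and descent. Section 6 proves Theorems A(2) and B.

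### 1.5. Notation and conventions

1. $K$ is the field of convergent Puiseux series with coefficients in $k$. We write $X_t$ for the fiber at a small nonzero value of a suitable root of $t$.
2. $\mathbb K=\bar k(\!(t^{\mathbb R})\!)$ is the Hahn series field. It is complete, algebraically closed and abstractly isomorphic to $\mathbb C$.
3. $X^{\rm an}$ is the Berkovich space of $X_{\mathbb K}$, with underlying topological space $|X^{\rm an}|$. The map $\operatorname{trop}:|X^{\rm an}|\to\mathbb{TP}^N$ has image $\Sigma_X$.
4. $H^*(X,-)$ denotes étale cohomology of $X_{\mathbb K}$. For smooth projective $X$ it agrees with the cohomology of $X_t$, by spreading out and smooth proper base change.
5. $\mathcal F_p$ and $\mathcal F^p$ are the integral coefficient systems of [IKMZ].
6. A term of a series is *dominant* at a point if it has minimal valuation there.

## 2. Tropically smooth families

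In this section we fix the notion of smoothness and record three lemmas.

A closed subscheme of a torus is *linear* if it is cut out by affine linear equations in some basis of characters. The empty scheme is allowed. Linearity is preserved by products, by pullback along a projection onto a direct factor, and by embedding the torus as a coset of a subtorus.

For $w\in\mathbb R^{N+1}$ and $I\subsetneq\{0,\dots,N\}$, let $U(w,I)\subset\mathbb P^{N,\rm an}$ be the affinoid domain of points that have homogeneous coordinates with
$$\operatorname{val}x_j=w_j\quad(j\notin I),\qquad \operatorname{val}x_i\ge w_i\quad(i\in I).$$
The functions $t^{-w_j}x_j$ identify its reduction with $\mathbb G_m^{N-|I|}\times\mathbb A^I$. We write $\operatorname{in}_{w,I}X$ for the special fiber of the flat model of $X^{\rm an}\cap U(w,I)$ in these coordinates. For $I=\varnothing$ this is the usual initial degeneration.

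**Definition 2.1.** A family $X\subset\mathbb P^N$ of pure dimension is *tropically smooth with bound $R\geq 0$* if
$$\operatorname{in}_{w,I}X=L\times\mathbb A^I\quad\text{with $L$ linear}$$
for all $w$ and all $I\subset\{i: w_i>R+\min w\}$.

These models are smooth, and the $x_i$ with $i\in I$ are part of a system of coordinates on them. Hence $X$ is smooth and transverse to all coordinate subspaces, and $L$ is an initial degeneration of $X\cap\{x_i=0,\ i\in I\}$. In particular, $L$ does not depend on the $w_i$ with $i\in I$. Coordinate hyperplane sections of $X$ are again tropically smooth.

**Lemma 2.2.** *Let $X$ be tropically smooth. Each fiber of $\operatorname{trop}:X^{\rm an}\to\Sigma_X$ is contractible, and it has the same étale cohomology with finite coefficients as the corresponding linear space $L$. Consequently, $\operatorname{trop}$ induces an isomorphism on topological cohomology over every closed subset of $\Sigma_X$.*

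*Proof.* The fiber is the generic fiber of a smooth affine formal scheme with connected special fiber $L$. Such a space is contractible by [Be99, Theorem 5.2], and it has the étale cohomology of $L$ by [Be94, Corollaries 4.5 and 5.4]. The last statement is the Vietoris–Begle theorem. ∎

**Lemma 2.3.** *Consider finitely many functions $f_i(u)=\min_a(h_i(a)+\langle a,u\rangle)$. Assume that they have finitely many terms, or that they are tropical theta functions for a common period lattice. There is $\Delta>0$ with the following property. For every $u$, there is a point $u'$ at which all terms with $h_i(a)+\langle a,u\rangle\le f_i(u)+\Delta$ are dominant in their respective $f_i$. Replacing all $h_i$ by $Ah_i$ replaces $\Delta$ by $A\Delta$.*

*Proof.* Up to periods, only finitely many sets of terms can be simultaneously within $1$ of dominance. Suppose that such a set is nowhere simultaneously dominant. Its largest gap is then a positive function of $u$. This function is polyhedral in the first case and proper in the second, so it has a positive minimum. ∎

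**Lemma 2.4** (Lefschetz). *Let $V$ be smooth, projective and of pure dimension. Let $V'$ be the common zero locus of $c$ sections of an ample line bundle. Then $H^i(V,V')=0$ for $i\le\dim V-c$, with any constant coefficients. The same holds equivariantly for a finite group preserving $V'$.*

*Proof.* The complement is a union of $c$ smooth affine varieties, so its homology vanishes above degree $\dim V+c-1$. Apply Poincaré duality, and then the Hochschild–Serre spectral sequence. ∎

## 3. The comparison theorem

In this section we prove Theorem A(1). The group $\operatorname{Gal}(\bar k/k)$ acts on $\mathbb K$ through the coefficients. It fixes $K$ and preserves valuations.

**Proposition 3.1.** *Let $X$ be a tropically smooth family over $k$. For $A=\mathbb Z/\ell^s$ or $\mathbb Z_\ell$, there is a Galois-equivariant spectral sequence*
$$E_2^{q,p}=H^q(\Sigma_X,\mathcal F^p\otimes A)(-p)\;\Longrightarrow\;H^{p+q}(X,A).$$

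*Proof.* Put $m=\ell^s$, and let $\pi$ be the map from the étale site of $X^{\rm an}$ to $\Sigma_X$. Analytic and algebraic étale cohomology agree [Be93, §7.5]. By continuity [Be93, §4.3] and Lemma 2.2, the stalk of $R^p\pi_*\mu_m^{\otimes p}$ at $w$ is $H^p(L,\mu_m^{\otimes p})$, where $L$ is the initial degeneration at $w$.

Let $\mathcal M$ be the sheaf on $\Sigma_X$ whose stalk at $w$ is the character lattice of the torus orbit over $w$. Kummer classes of monomials give a map
$$\textstyle\bigwedge^p\mathcal M/m\longrightarrow R^p\pi_*\mu_m^{\otimes p}.$$
On stalks this is restriction from the torus to $L$. By the theorems of Orlik–Solomon and Zharkov [Zh], the integral cohomology of $L$ is the free quotient $\mathcal F^p(w)$ of $\bigwedge^p\mathcal M_w$. Hence $R^p\pi_*\mu_m^{\otimes p}=\mathcal F^p/m$.

The Galois group fixes monomials, so it acts trivially on this sheaf. We take the Leray spectral sequence and untwist. All terms are finite, so we may pass to the limit over $s$. ∎

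*Proof of Theorem A(1).* Choose a Galois element $\sigma$ whose cyclotomic character $g\in\mathbb Z_\ell^\times$ has order $d$ modulo $\ell$. It acts on $E_r^{q,p}$ by $g^{-p}$, so
$$(g^{r-1}-1)\,d_r=0.$$
The terms vanish unless $0\le p,q\le n$, so $d_r=0$ for $r>n$. For $2\le r\le n\le d$, the number $g^{r-1}-1$ is a unit. The spectral sequence therefore degenerates.

The primary decomposition of $H^m(X,\mathbb Z_\ell)$ under $\sigma$ separates graded pieces whose indices $p$ are distinct modulo $d$. The only possible coincidence is between $p=0$ and $p=n=d$, and it requires $m=n$. In that case the quotient piece $H^0(\Sigma_X,\mathcal F^n)\otimes\mathbb Z_\ell$ is free, so the extension splits.

This proves the formula in cohomology. The formula in homology follows from the universal coefficient theorem. ∎

## 4. Folding

In this section we construct covers on which $\mathcal O(1)$ acquires a root.

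Index the coordinates of $\mathbb P^N$ by $\mathbb Z/(N+1)$, and fix $e\ge1$. Consider the simplex $\{a\in\mathbb R_{\ge0}^{N+1}:\sum a_i=e\}$. The hyperplanes $\sum_{i\in S}a_i\in\mathbb Z$, for proper cyclic intervals $S$, cut it into unimodular simplices called *alcoves* [KKMS]. This triangulation is induced by the heights $h(a)=\sum_S(\sum_{i\in S}a_i)^2$.

Give a lattice point the *color* $c(a)=\sum_i ia_i\in\mathbb Z/(N+1)$. The vertices of an alcove can be ordered so that each is obtained from the previous one by moving a unit from some $a_i$ to $a_{i+1}$. Hence they carry each color exactly once. For an integer $A>0$, put
$$\psi_c(y)=\sum_{c(a)=c}t^{Ah(a)}y^a.$$
At any point, the dominant terms $t^{Ah(a)}y^a$ have distinct colors. Thus the $\psi_c$ have no common zero. They define a finite flat map $\psi:\mathbb P^N\to\mathbb P^N$ with $\psi^*\mathcal O(1)=\mathcal O(e)$.

**Proposition 4.1** (Folding). *Let $X\subset\mathbb P^N$ be tropically smooth with bound $R$. Let $A$ be large in terms of $N$, $e$ and $R$, and put $X'=\psi^{-1}(X)$.*

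1. *The family $X'$ is tropically smooth, and $\Sigma_{X'}$ depends only on $\Sigma_X$ and $\psi$.*
2. *Let $\Omega=\{v:\max v-\min v\le R+1\}$. For each alcove, $\psi$ maps the domain over a neighborhood of its dual vertex isomorphically onto $\operatorname{trop}^{-1}(\Omega)$. The fiber over the vertex maps onto $\operatorname{trop}^{-1}(0)$.*
3. *The pullback $H^*(|X^{\rm an}|,\mathbb F_\ell)\to H^*(|X'^{\rm an}|,\mathbb F_\ell)$ is injective.*

*Proof.* (1) Fix $w$. Let $\mu$ be the least valuation of a term at $w$, and let $\sigma$ be the set of exponents whose terms have valuation at most $\mu+R$. By Lemma 2.3, $\sigma$ lies in an alcove. Let $I$ be the set of colors missing from $\sigma$.

For $c\notin I$, the polynomial $\psi_c$ has a single dominant term, and we let $v_c$ be its valuation. For $c\in I$, choose $v_c>\mu+R$ below the valuations of all terms of $\psi_c$.

Let $I'\subset\{i:w_i>R+A\max h+\min w\}$. No monomial in $\sigma$ involves a variable $y_i$ with $i\in I'$. Indeed, replacing that variable by one of minimal valuation would lower the valuation of the term by more than $R$.

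Hence $\psi$ maps $U(w,I')$ into $U(v,I)$. Its reduction is
$$\mathbb G_m^{N-|I'|}\times\mathbb A^{I'}\to\mathbb G_m^{|\sigma|-1}\times\mathbb A^I,\qquad y\mapsto\big((y^a)_{a\in\sigma},\,0\big).$$
By unimodularity, the first component is a projection onto a direct factor of the torus. The preimage of $\operatorname{in}_{v,I}X=L\times\mathbb A^I$ is therefore $L'\times\mathbb A^{I'}$, with $L'$ linear of the same codimension as $L$.

By the Jacobian criterion, local equations of the model of $X$ pull back to equations of a smooth model of $X'$ with this special fiber. So $X'$ is tropically smooth. Moreover, $w\in\Sigma_{X'}$ if and only if $v\in\Sigma_X$.

(2) Consider the region where the $N+1$ terms of the alcove have valuations within $R+1$ of each other. For large $A$, all other terms have strictly larger valuation there. On this region $\psi$ is a monomial isomorphism multiplied by functions of the form $1+f$ with $|f|<1$, so it is an isomorphism.

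(3) Normalize $\min v=0$. The truncation $v_i\mapsto\min(v_i,R+1)$ is a deformation retraction of $\Sigma_X$ onto $\Sigma_X\cap\Omega$. By Lemma 2.2, the inclusion of $X^{\rm an}\cap\operatorname{trop}^{-1}(\Omega)$ in $X^{\rm an}$ is an isomorphism on topological cohomology. By (2), this inclusion factors through $X'^{\rm an}$. ∎

## 5. Descent

In this section we embed free quotients.

**Proposition 5.1** (Descent). *Let a finite group $\Gamma$ permute the coordinates of $\mathbb P^N$, where $N\ge0$, and let $Y\subset\mathbb P^N$ be invariant and tropically smooth. Let $n,m\ge1$. There exist*

* *a power $B$ of a Tate curve over $K$, whose factors are permuted freely by $\Gamma$,*
* *a $\Gamma$-linearized line bundle $\mathcal L$ on $B$, and*
* *a smooth $n$-dimensional complete intersection $W\subset B$ of invariant ample divisors, with $\Gamma$ acting freely on $|W^{\rm an}|$,*

*such that the following holds. For every character $\chi:\Gamma\to k^\times$, suitable invariant sections of $(\mathcal O(1)\boxtimes\mathcal L^m)\otimes\chi$ embed $Z=(Y\times W)/\Gamma$ as a tropically smooth family $Z_\chi\subset\mathbb P^M$. The integer $M$, the bound and the tropicalization of $Z_\chi$ are independent of $\chi$.*

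The coordinates on $Z$ will be theta series that are linear in the coordinates $x_0,\dots,x_N$ of $Y$. We arrange that their tropical hypersurfaces meet unimodularly, and that their dominant terms determine the position of a point. Throughout, $R$ is a bound for $Y$.

### 5.1. Theta functions

Put $g=|\Gamma|$ and $s=2gn$. Let $T$ be the torus with coordinates $z_{\gamma,i}$, for $\gamma\in\Gamma$ and $1\le i\le s$, and with character lattice $\Lambda$. Set $z_{\gamma,0}=1$. For a pair $r=(i,j)$ with $0\le i<j\le s$, let $r_\gamma\in\Lambda$ be the exponent of $z_{\gamma,j}/z_{\gamma,i}$. The group $G=\mathbb Z^{gs}\rtimes\Gamma$ acts on $\mathbb R^{gs}$ by isometries of the maximum norm.

A *system* $C$ of even size $P$ assigns to each $r$ a list $C_r$ of $P$ rational numbers with sum zero. Its *walls* are the hyperplanes $\langle r_\gamma,u\rangle\in c+\mathbb Z$ for $c\in C_r$. They form the corner locus of
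$$\varphi_C(u)=\sum_{\gamma,r}\sum_{c\in C_r}\min_{j\in\mathbb Z}\Big(\tbinom j2+j(\langle r_\gamma,u\rangle-c)\Big).$$

A finite collection of systems is *simple* if the walls through any point, counted with multiplicity, have independent normals. This is an open and dense condition. Since root systems of type $A$ are totally unimodular, these normals are then part of a basis of $\Lambda$.

For simple $C$, the slopes of $\varphi_C$ identify the chambers with $\Lambda$, and $\varphi_C(u)=\min_a(h_C(a)+\langle a,u\rangle)$ for suitable heights $h_C$. The dual subdivision consists of unimodular parallelotopes. The group $G$ acts on $\Lambda$ through its action on chambers.

For a positive integer $A$, put $B=T/t^{A\mathbb Z^{gs}}$. For $\lambda\in\mathbb Z^{gs}$ we have
$$\varphi_C(u+\lambda)=\varphi_C(u)-P\sum_{\gamma,r}\Big(\langle r_\gamma,\lambda\rangle\langle r_\gamma,u\rangle+\tbinom{\langle r_\gamma,\lambda\rangle}{2}\Big).$$
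Hence there is an ample $\Gamma$-linearized line bundle $\mathcal L_0$ on $B$, independent of $C$, such that every series $\sum_ac_at^{Ah_C(a)}z^a$ with periodic coefficients $c_a\in K$ is a section of $\mathcal L_0^P$. These series converge for small complex $t$, and everything is defined over $K$.

We now triangulate the parallelotopes. Number the components of $\mathbb R\setminus(C_r+\mathbb Z)$ consecutively. For a chamber $a$, let $b_{\gamma,r}(a)\in\{0,1\}$ be the parity of the component containing the values of $r_\gamma$ on $a$. Put
$$\varepsilon_C(a)=-\Big(\sum_{\gamma,r}b_{\gamma,r}(a)\Big)^2.$$
This function is $G$-invariant because $P$ is even. On each parallelotope it has the form $-(\text{const}+b_1+\dots+b_l)^2$ in $0/1$ coordinates. It therefore induces the staircase triangulation, which is unimodular. We will use the heights $\tilde h_C=h_C+\eta\,\varepsilon_C$ for a small rational $\eta>0$.

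### 5.2. Choosing the sections

**Step 1: Cutting systems.** Let $\mathfrak B$ be the set of $u$ such that, for some $\gamma\ne\gamma'$, at least $n+2$ of the numbers $u_{\gamma,i}-u_{\gamma',i}$, $0\le i\le s$, agree modulo $\mathbb Z$. It has codimension at least $n+1$, and it contains every point with nontrivial stabilizer in $G$.

Choose $gs-n$ general systems of size $2$, which we call the *cutting systems*. By a dimension count, no point of $\mathfrak B$ lies on a wall of each of them. Let $\mathcal K$ be a closed $G$-invariant neighborhood, disjoint from $\mathfrak B$, of the set of points that do lie on a wall of each. Choose $\delta>0$ with
$$\|\tau u-u\|>4\delta\qquad(u\in\mathcal K,\ 1\ne\tau\in G).\tag{5.1}$$

**Step 2: Coordinate systems.** Call a system *fine* if its chambers have diameter less than $\delta$. Fix a large even multiple $P$ of $m$. We claim that, for each $u\in\mathcal K$, there are finitely many fine simple systems of size $P$ whose walls avoid $u$ and whose slopes at $u$ have differences generating $\Lambda$.

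Call $r_\gamma$ *separated* if $\langle r_\gamma,u\rangle\not\equiv\langle r_{\gamma'},u\rangle$ modulo $\mathbb Z$ for all $\gamma'\ne\gamma$. Fix $\gamma$. Since $u\notin\mathfrak B$, each index lies in at most $(g-1)n$ pairs that are not separated. The separated pairs thus form a graph on $\{0,\dots,s\}$ of minimal degree at least $s/2$, and this graph is connected. So the separated $r_\gamma$ generate $\Lambda$.

Given a separated $r_\gamma$, take a fine system with an element of $C_r$ just below $\langle r_\gamma,u\rangle$. Move that element across this value, and move another element slightly in the opposite direction to preserve the sum. The slope at $u$ changes by $\pm r_\gamma$. This proves the claim.

By compactness, $\mathcal K$ is covered by the $G$-translates of finitely many open sets $\mathcal U_\alpha$ whose closures avoid the walls of such a collection of systems. A *type* is a triple $(\alpha,C,j)$, where $C$ is one of the systems for $\alpha$ and $0\le j\le N$.

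Put $\rho=4(gs+N)+3$. For each type, choose $\rho+1$ small perturbations of $C$, so that all these systems and the cutting systems form a simple collection. We index the perturbed systems by the letter $F$. They will correspond to the coordinates of $\mathbb P^M$. If $F$ has type $(\alpha,C,j)$, we write $j_F=j$, and we write $a_F$ for its slope on $\mathcal U_\alpha$.

**Step 3: Weights.** Let $\Lambda^\circ\subset\Lambda$ be the set of exponents with trivial stabilizer in $G$, for systems of size $P$. By (5.1), it contains each $a_F$.

For every $F$ and every $G$-orbit in $\Lambda^\circ\times\{0,\dots,N\}$, choose a positive rational number. We require that every nontrivial combination of these finitely many numbers with coefficients in $\{0,\pm1\}$ has absolute value greater than $R$. Let $E$ be an integer greater than their sum.

Let $\beta_F(a,j)$ be the number attached to the orbit of $(a,j)$, decreased by $3E$ if this is the orbit of $(a_F,j_F)$. The pairs in that orbit are called *boosted*. Nontrivial $\{0,\pm1\}$-combinations of the orbit values of the $\beta_F$ still have absolute value greater than $R$.

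**Step 4: Scales.** For each system, let $\sigma(u)$ be the set of $a$ for which $A(\tilde h(a)+\langle a,u\rangle)$ is within $4E$ of its minimum. Choose $\eta$ small and then $A$ large. By Lemma 2.3 and compactness, we obtain the following.

* **(P1)** Choose a base point in each $\sigma(u)$. The differences with the other points, taken over all systems, are jointly part of a basis of $\Lambda$.
* **(P2)** For $u\in\mathcal K$, every chamber in $\sigma_F(u)$ is contained in the $\delta$-ball around $u$. By (5.1), these chambers lie in $\Lambda^\circ$ and in distinct $G$-orbits.
* **(P3)** If $u\in\mathcal U_\alpha$ and $F$ has a type $(\alpha,C,j)$, then $\sigma_F(u)=\{a_F\}$.
* **(P4)** If $u\notin\mathcal K$, then $|\sigma(u)|=1$ for some cutting system.

Let $W\subset B$ be the common zero locus of the invariant sections $\Theta=\sum_at^{A\tilde h(a)}z^a$ of the cutting systems. It is smooth of dimension $n$ by (P1). By (P4), the vector $u=\operatorname{val}(z)/A$ lies in $\mathcal K$ at every point of $W^{\rm an}$. Hence $\Gamma$ acts freely on $|W^{\rm an}|$.

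Finally, put $\mathcal L=\mathcal L_0^{P/m}$ and
$$F=\sum_{a\in\Lambda^\circ}\sum_{j=0}^N\zeta_F(a)\,t^{A\tilde h_F(a)+\beta_F(a,j)}z^ax_j .$$
Since $G$ acts freely on $\Lambda^\circ$, we can choose the roots of unity $\zeta_F(a)$ so that $F$ is an invariant section of $(\mathcal O(1)\boxtimes\mathcal L^m)\otimes\chi$. Only the $\zeta_F(a)$ depend on $\chi$.

### 5.3. Dominant terms

The *position* of a point of $(Y\times T)^{\rm an}$ is the pair $(u,v)$, where $u=\operatorname{val}(z)/A$ and $v=(\operatorname{val}x_j)_j$, normalized by $\min v=0$. We only consider $u\in\mathcal K$. Let $\mu_F$ be the least valuation of a term of $F$.

For each $a$, the minimum of $\beta_F(a,j)+v_j$ lies in $[-3E,E]$. So the dominant terms of $F$ have exponents in $\sigma_F(u)$. By (P2), at most one boosted term has its exponent there. Comparing terms with the same exponent gives three further facts.

* **(D1)** A dominant term involving $x_j$ with $v_j>E$ is boosted.
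* **(D2)** If $u\in\mathcal U_\alpha$, $F$ has type $(\alpha,C,j)$ and $v_j<2E$, then $z^{a_F}x_j$ gives the only dominant term.
* **(D3)** Suppose that a boosted term with exponent in $\sigma_F(u)$ involves $x_j$, and that $v_j>E$. Then the least valuation of the other terms depends only on $u$ and the coordinates $v_i\le E$.

By (D2), the $F$ have no common zero on $Y\times W$. They define a morphism $\phi:Z\to\mathbb P^M$.

Let $\Xi$ be the character lattice of the torus of $\mathbb P^N\times T$. Put $J_0=\{j:v_j\le R\}$, and let $\Xi_0$ be spanned by the $x_i/x_j$ with $i,j\in J_0$.

**Lemma 5.2.** *In each $F$ and each $\Theta$, divide the other dominant monomials by a chosen one. The resulting ratios, together with a basis of $\Xi_0$, are part of a basis of $\Xi$. In particular, at most $gs+N$ of the $F$ have more than one dominant term.*

*Proof.* Form a bipartite graph. Its vertices on one side are $\bigsqcup_F\sigma_F(u)$. On the other side they are $\{0,\dots,N\}$, with $J_0$ collapsed to one vertex. Each dominant term of an $F$ gives an edge.

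Two edges at $a\in\sigma_F(u)$ satisfy $\beta_F(a,i)+v_i=\beta_F(a,j)+v_j$. Summing around a cycle gives a $\pm1$-combination of values of the $\beta_F$ with absolute value at most $R$. These values belong to distinct orbits by (P2), which contradicts Step 3. So the graph is a forest.

The incidence vectors of the edges of a forest are part of a basis of the free abelian group on the vertices. Their differences within each $F$ are then part of a basis of the sublattice of vectors that have degree zero on each $\sigma_F(u)$ and on the other side. By (P1), this sublattice and the ratios coming from the $\Theta$ embed jointly as a direct summand of $\Xi/\Xi_0$. ∎

Call $j$ *visible* if $x_j$ occurs in the unique dominant term of some $F$, and *hidden* otherwise. A hidden index has $v_j\ge2E$ by (D2).

For hidden $j$, consider all $F$ as in (D3). For each of them, the boosted term ties with the least other term at one value of $v_j$. Let $v_j^*$ be the largest of these values. Then $v_j^*\le v_j$ because $j$ is hidden, and $v_j^*\ge2E$ by (D2). For visible $j$, put $v^*_j=v_j$.

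By (D1) and (D3), the visible set, the vector $v^*$ and all $\mu_F$ are unchanged when each hidden coordinate varies in $[v_j^*,\infty]$.

### 5.4. Separating points

The differences $\mu_F-\mu_{F'}$ are bounded, say by $R_1$. Fix $\omega\in\mathbb R^{M+1}$ and $I\subset\{F:\omega_F>R_1+\min\omega\}$. At a point of $\phi^{-1}U(\omega,I)$, every $F\in I$ satisfies $\operatorname{val}F>\mu_F$. So such an $F$ has more than one dominant term.

**Lemma 5.3.** *After a small general perturbation of the numbers chosen in Step 3, the following holds for all such $\omega$ and $I$. Any two points of $\phi^{-1}U(\omega,I)$ have lifts to $(Y\times T)^{\rm an}$ with the same $u$, the same visible set and the same $v^*$.*

*Proof.* Take lifts $x,x'$ with positions $(u,v)$ and $(u',v')$, where $u,u'$ lie in a fixed bounded set. There is a constant $\kappa$ with $\operatorname{val}F(x)=\operatorname{val}F(x')+\kappa$ for all $F\notin I$.

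Suppose that $F$ has a single dominant term at each point, and that these terms lie in different $G$-orbits. This gives a linear equation in the $2(gs+N)+3$ unknowns $u,v,u',v',\kappa$. Its constant term involves the difference of two independent weights of $F$.

If there are more such equations than unknowns, the weights satisfy a nontrivial affine relation. Only finitely many relations can arise in this way, and we perturb the weights to avoid all of them. The inequalities in Step 3 are preserved.

Together with Lemma 5.2, this shows that all but at most $\rho$ of the $F$ have single dominant terms at $x$ and $x'$ that lie in the same orbit. Each type therefore contains such an $F$.

Translate $x$ so that $u\in\mathcal U_\alpha$, and choose one such $F$ of each type $(\alpha,C,j)$. By (P2), the element $\tau_F\in G$ matching the two terms satisfies $\|\tau_Fu'-u\|\le2\delta$. By (5.1), it is independent of $F$. After translating $x'$, the chosen $F$ have the same dominant terms at both points.

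Take $j$ with $v_j=0$. By (D2), we get $A\langle a_F,u-u'\rangle-v'_j=\kappa$ for the chosen $F$ with $j_F=j$. The differences of their slopes generate $\Lambda$, so $u=u'$ and $\kappa\le0$. By symmetry, $\kappa=0$. Using (D2) again, we find that $v_j=v_j'$ whenever either is less than $2E$.

Finally, let $j$ be visible at $x$ through $F$, with $v_j\ge2E$. The dominant term of $F$ is boosted, and $\operatorname{val}F(x)$ is smaller than the valuation of every other term. By (D3), the least valuation of the other terms is the same at $x'$. Since $\operatorname{val}F(x')=\operatorname{val}F(x)$, we get $v_j'=v_j$, and $j$ is visible at $x'$. Thus the visible coordinates agree, and they determine $v^*$. ∎

### 5.5. Proof of Proposition 5.1

Suppose that $\phi^{-1}U(\omega,I)$ is nonempty, and let $(u,v^*)$ be given by Lemma 5.3. Let $\mathcal V\subset(Y\times T)^{\rm an}$ be the affinoid domain defined by
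$$\operatorname{val}z=Au,\qquad\operatorname{val}x_j=v_j^*\ \ (j\text{ visible}),\qquad\operatorname{val}x_j\ge v^*_j\ \ (j\text{ hidden}).$$
Since $u$ has trivial stabilizer, we may normalize $\omega$ and identify $\phi^{-1}U(\omega,I)$ with the subspace of $\mathcal V$ given by
$$\Theta=0,\qquad\operatorname{val}F=\omega_F\ \ (F\notin I),\qquad\operatorname{val}F\ge\omega_F\ \ (F\in I).\tag{5.2}$$

By the tropical smoothness of $Y$, the domain $\mathcal V$ has a smooth model. Its special fiber is the product of a linear space $L$ in the torus of $\Xi_0$, another torus, and one affine line for each hidden index.

*Coordinates on the special fiber.* Apply Lemma 5.2 at $(u,v^*)$. By (D1), the initial form of each $F$ contains at most one hidden variable, and only in one term.

For hidden $j$, the initial forms containing $x_j$ have the shape $z^a(cx_j+\sum_ic_iy_{F,i})$. Here the $y_{F,i}$ are monomials free of hidden variables, and the sum is nonempty. Choose one of these monomials and call it $y^{(j)}$. Replace the basis elements $y_{F,i}/x_j$ by $\xi_j=x_j/y^{(j)}$ and the nontrivial ratios $y_{F,i}/y^{(j)}$.

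We obtain a basis of $\Xi$ that consists of the $\xi_j$ and a basis of the lattice $\Xi'$ of monomials free of hidden variables. We choose it to contain a basis of $\Xi_0$ in which $L$ is linear.

Each initial form is now a monomial free of hidden variables times an affine linear function $\lambda_F$ or $\lambda_\Theta$ of the basis elements outside $\Xi_0$. The nonconstant $\lambda$ have independent linear parts. So the corresponding normalized functions define a smooth map from the model of $\mathcal V$ to an affine space.

*The model of (5.2).* Call $F$ a *leg* if $\omega_F>\mu_F$. Every element of $I$ is a leg. Pulling back along the smooth map above, we see that (5.2) has a smooth model with special fiber
$$S\times\mathbb G_m^{\{\text{legs}\}\setminus I}\times\mathbb A^I.$$
Here $S$ is defined in the special fiber of $\mathcal V$ by $\lambda_\Theta=0$, by $\lambda_F=0$ for the legs, and by $\lambda_F\ne0$ for the other $F$.

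Each $\xi_j$ is an affine linear function of some $\lambda_F$ and the basis of $\Xi'$. Hence that basis, together with the nonconstant $\lambda_F$ for the $F$ that are not legs, embeds $S$ as a linear subspace of a torus. Let $Q$ be the product of this torus with $\mathbb G_m^{\{\text{legs}\}\setminus I}$.

*The embedding.* The reductions of the ratios $F/F'$, for $F,F'\notin I$, are monomials on $Q$ up to constants. We claim that they generate its character lattice.

The $F$ with a single dominant term at $(u,v^*)$ give all of $\Xi'$. Indeed, they give $\Lambda$ by (D2) and Step 2, and they give each visible variable by definition. Every remaining coordinate of $Q$ is attached to some $F$, and modulo $\Xi'$ it is the reduction of a ratio $F/F'$. This proves the claim.

Thus $Q$ is identified with a coset of a subtorus. On special fibers, $\phi$ is then a closed embedding with image $L'\times\mathbb A^I$ for some linear $L'$. By completeness, it is a closed embedding of the formal models.

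The domains $U(\omega,I)$ cover $\mathbb P^M$. So $\phi$ is a closed embedding, and its image is tropically smooth with bound $R_1$.

Finally, changing $\chi$ only multiplies the coefficients of the initial forms by roots of unity. By Lemma 5.2, a translation of the torus that is trivial on $\Xi_0$ absorbs this change, up to scaling each form. So the nonemptiness of $S$ does not depend on $\chi$, and neither does the tropicalization. ∎

## 6. Counterexamples

In this section we combine folding and descent to prove Theorems A(2) and B.

### 6.1. Sharpness of the bound

Put $\Gamma=\mathbb Z/\ell$ and $d=[k(\mu_\ell):k]$. Cohomology in this subsection has coefficients in $\mathbb F_\ell$, and $H^*_\Gamma$ denotes equivariant cohomology.

**Lemma 6.1.** *There is a connected tropically smooth family $Y$ of dimension $d-1$ over $k$, invariant under a permutation action of $\Gamma$, with the following property. Some class $z\in H^{d+1}_\Gamma(\Sigma_Y)$ has nonzero image in $H^{d+1}_\Gamma(Y)$, and this image is a multiple of $c_1(\mathcal O(1))$.*

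*Proof.* Let $V=k(\zeta_\ell)$, viewed as a $d$-dimensional vector space over $k$. A generator $\gamma$ of $\Gamma$ acts by multiplication by $\zeta_\ell$, so $\Gamma$ acts freely on $V_{\bar k}\setminus\{0\}$.

For general linear forms $f_0,f_1$ on $V$, any $d$ of the $2\ell$ forms $x_{2i+b}=f_b\circ\gamma^i$ are independent. To see this, expand the determinant in an eigenbasis. As a polynomial in $f_0$ and $f_1$, its coefficients are products of minors of the matrix $(\zeta_\ell^{ia})$. All these minors are nonzero by Chebotarëv's theorem [SL].

We obtain a linear subspace $\mathbb P(V)\subset\mathbb P^{2\ell-1}$ in general position, which is tropically smooth with bound $0$. The element $\gamma$ shifts the coordinates by $2$. Its eigenlines in $V$ are fixed points lying over $0\in\mathbb{TP}^{2\ell-1}$.

If $d=1$, take $Y=\mathbb P(V)$. This is a point, and $c_1(\mathcal O(1))$ is a nonzero element of $H^2(\Gamma)=H^2_\Gamma(\Sigma_Y)$.

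Now let $d\ge2$. Take the folding map $\psi$ of degree $e=\ell+1$, and put $Y=\psi^{-1}(\mathbb P(V))$. Shifting exponents by $2$ changes colors by $2e\equiv2$ modulo $2\ell$. So $\psi$ is equivariant, also on the affine cones.

*There are at least two tropical fixed points.* Consider the points $(\alpha,\beta,\dots,\alpha,\beta)$ with $\alpha,\beta>0$ and $\alpha+\beta=e/\ell$. Such a point lies in the interior of an alcove exactly when $\alpha\notin\frac1\ell\mathbb Z$. As $\alpha$ varies, we find $e$ distinct $\Gamma$-stable alcoves. By Proposition 4.1(2), the dual vertex of every stable alcove lies under a fixed point of $Y(\mathbb K)$.

These vertices are all the fixed points of $\Sigma_Y$. Indeed, at most $d-1$ coordinates of a point of $\mathbb P(V)$ have non-minimal valuation. So at a point of $\Sigma_Y$ the dominant exponents carry at least $2\ell-d+1>\ell$ colors. At a fixed point these colors form a $\Gamma$-stable set, so all $2\ell$ colors occur.

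The action on $\Sigma_Y$ is free away from these vertices, and $\dim\Sigma_Y=d-1$. Therefore
$$H^{d+1}_\Gamma(\Sigma_Y)\cong\bigoplus_{\Sigma_Y^\Gamma}H^{d+1}(\Gamma).$$
This space has dimension at least $2$. It injects into $H^{d+1}_\Gamma(Y)$, as we see by restricting to the fixed points of $Y(\mathbb K)$.

*Multiplication by $c_1(\mathcal O(1))$ has small cokernel.* Identify $\mathbb K$ with $\mathbb C$, and let $S$ be the link of the affine cone over $Y$. This cone is a $d$-dimensional complete intersection with an isolated singularity. So $S$ is a $(d-2)$-connected closed oriented manifold of dimension $2d-1$ [Ha].

The group $\Gamma$ acts freely on $S$, because it acts freely on $V_{\mathbb K}\setminus\{0\}$. By the Gysin sequence, the cokernel of
$$c_1(\mathcal O(1)):H^{d-1}_\Gamma(Y)\to H^{d+1}_\Gamma(Y)$$
embeds in
$$H^{d+1}(S/\Gamma)\cong H_{d-2}(S/\Gamma)\cong H_{d-2}(\Gamma)\cong\mathbb F_\ell.$$
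Hence some nonzero $z\in H_\Gamma^{d+1}(\Sigma_Y)$ maps to zero in this cokernel. ∎

*Proof of Theorem A(2).* Let $n\ge d+1$. Apply Proposition 5.1 to $Y$, with $m=\ell$ and $\chi=1$. Intersect $Z=(Y\times W)/\Gamma$ with $d-1$ coordinate hyperplanes. We obtain a tropically smooth family $X$ of dimension $n$. The maps
$$H^{d+1}_\Gamma(Y)\to H^{d+1}_\Gamma(Y\times B)\to H^{d+1}_\Gamma(Y\times W)=H^{d+1}(Z)\to H^{d+1}(X)$$
are injective. For the first, use that $\Gamma$ fixes the origin of $B$. For the others, use Lemma 2.4 and $d+1\le n$.

Let $\tilde X\subset Y\times W$ be the preimage of $X$. The group $\Gamma$ acts freely on $|\tilde X^{\rm an}|$, so $z$ pulls back to a class $z_X\in H^{d+1}(|X^{\rm an}|)$. Its image in $H^{d+1}(X)$ is nonzero, so $z_X\ne0$.

The line bundle $\mathcal O_X(1)$ descends from $\mathcal O(1)\boxtimes\mathcal L^\ell$, and $\mathcal L^\ell$ has trivial equivariant Chern class modulo $\ell$. Hence the image of $z_X$ is a multiple of $c_1(\mathcal O_X(1))$.

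Now let $X'$ be the folding of $X$ of degree $\ell$. By Proposition 4.1(3) and Lemma 2.2, the class $z_X$ pulls back to a nonzero element of $H^{d+1}(\Sigma_{X'})$. Its image in $H^{d+1}(X')$ is a multiple of $c_1(\mathcal O_{X'}(\ell))=0$.

Thus the edge map $H^{d+1}(\Sigma_{X'})\to H^{d+1}(X')$ of the spectral sequence in Proposition 3.1 is not injective. Some differential is therefore nonzero, which gives the strict inequality for $X'$. By the universal coefficient theorem, the formula in Theorem A(1) would force equality. ∎

### 6.2. Varieties with the same tropicalization

We use the following case of Deligne's connectedness theorem [FL, Theorem 9.2]. Let $V$ be a smooth connected complex projective variety with $\dim V\ge M+2$, and let $f:V\to\mathbb P^M\times\mathbb P^M$ be finite. Then the preimage $V'$ of the diagonal is connected, and there is an exact sequence
$$\pi_2(V)\to\mathbb Z\to\pi_1(V')\to\pi_1(V)\to1.$$
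The first map is the difference of the maps induced by the two components of $f$.

*Proof of Theorem B.* Put $m=\ell^\nu$, $\Gamma=\mathbb Z/m$ and $k=\mathbb Q(\mu_m)$. Apply Proposition 5.1 to $Y=\mathbb P^0$. We obtain embeddings $Z_\chi\subset\mathbb P^M$ of $Z=W/\Gamma$, all with the same tropicalization.

Fold them all by the same map $\psi$ of degree $m$. The families $Z'_\chi=\psi^{-1}(Z_\chi)$ are tropically smooth and again share their tropicalization. From now on we work on a complex fiber, with integral homology.

Since $n\ge2$, Lemma 2.4 gives
$$H_1(Z)=H_1(\pi_1(B)\rtimes\Gamma)=\mathbb Z^b\oplus\Gamma.$$
Here we used that $\pi_1(B)$ is a free $\mathbb Z[\Gamma]$-module. Apply Deligne's theorem to $Z_\chi\times\mathbb P^M$, mapped by the inclusion and by $\psi$. Since $\psi$ acts by $m$ on $\pi_2(\mathbb P^M)$, we get an exact sequence
$$0\to C\to H_1(Z'_\chi)\to H_1(Z)\to0$$
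with $C$ cyclic of order dividing $m$.

We have $\mathcal O_{Z_\chi}(1)=\mathcal N^m\otimes\eta_\chi$. Here $\mathcal N$ descends from $\mathcal L$, and $\eta_\chi$ is the flat line bundle attached to $\chi$. The line bundle $\xi=\mathcal O_{Z_\chi'}(1)\otimes\psi^*\mathcal N^{-1}$ satisfies $\xi^m=\psi^*\eta_\chi$. It therefore corresponds to a character of $H_1(Z'_\chi)$ whose $m$-th power is $\chi$.

We claim that $\xi$ maps $C$ isomorphically onto $\mu_m$. Otherwise $\xi^i$ is trivial on $C$ for some $0<i<m$. Then $\mathcal O_{Z'_\chi}(i)=\psi^*\mathcal N'$ for a line bundle $\mathcal N'$ on $Z$. It follows that $\mathcal N'$ is a direct summand of $\psi_*\mathcal O_{Z'_\chi}(i)$.

By Horrocks' criterion, $\psi_*\mathcal O_{\mathbb P^M}(i)$ is a direct sum of line bundles. The Krull–Schmidt theorem then gives $\mathcal N'=\mathcal O_{Z_\chi}(a)$ for some $a$. So $\mathcal O_{Z'_\chi}(i-ma)$ is trivial. This is impossible, since $i-ma\ne0$ and $\mathcal O(1)$ is ample.

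The torsion subgroup of $H_1(Z'_\chi)$ is consequently
$$\{(\gamma,\zeta)\in\Gamma\times\mathbb C^\times:\zeta^m=\chi(\gamma)\}.$$
If $\chi$ has order $\ell^j$, this group has two generators, order $\ell^{2\nu}$ and exponent $\ell^{\nu+j}$. It is therefore $\mathbb Z/\ell^{\nu+j}\oplus\mathbb Z/\ell^{\nu-j}$. We take $X_j=Z'_\chi$ for such a character. ∎
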